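\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
        {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bfseries}}
\makeatother

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
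\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\MC}{\mathrm{MC}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Parabolic cohomology and regular realizations\\
       of $\PSL_n(p^2)$ in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime modulo which one of $2,3,5,7$ is a quadratic
nonresidue. We show that $\PSL_n(p^2)$ has a regular realization over
$\QQ(t)$ for every $n\geq2$. This extends a theorem of Dettweiler and
Wewers from $n=2$ to all $n$. The realizations come from the parabolic
cohomology of local systems on double covers of modular curves. A second
construction shows that the density of the primes not covered tends to
zero as $n$ grows.
\end{abstract}

\section*{Introduction}

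A finite group is called \emph{regular over $\QQ$} if it is the Galois
group of an extension of $\QQ(t)$ in which $\QQ$ is algebraically closed.
Such extensions can be obtained from a local system on a punctured
projective line over $\QQ$, by letting some of its singular points move
and passing to parabolic cohomology. Dettweiler and Wewers \cite{DW}
computed the monodromy of this construction and applied it to
$\PSL_2(p^2)$. Their theorem is stated for $p\not\equiv1,4,16\bmod 21$,
although their example can give this group only when $21$ is a nonresidue
modulo $p$, see Remark \ref{gap}. They expected other variations to yield
further classical groups of small rank.

We show that the restriction to $n=2$ can be removed altogether.

\begin{thmA}
Let $p$ be an odd prime such that one of $2,3,5,7$ is a quadratic
nonresidue modulo $p$. Then $\PSL_n(p^2)$ is regular over $\QQ$ for every
$n\geq2$.
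\end{thmA}

These primes have density $15/16$. They include all odd primes with
$\bigl(\frac{21}{p}\bigr)=-1$ and all odd primes below $311$. More primes
become available as $n$ increases.

\begin{thmB}
Let $p$ be an odd prime, and let $\ell\equiv1\bmod4$ be a prime which is
a nonresidue modulo $p$. Then $\PSL_n(p^2)$ is regular over $\QQ$ for
every $n\geq3\ell^2/2$. In particular, the upper density of the primes
$p$ for which $\PSL_n(p^2)$ is not regular over $\QQ$ tends to $0$ as
$n\to\infty$.
\end{thmB}

The case $n=2$ of Theorem A is known. After work of Feit \cite{Feit},
Shiina \cite{Shiina} and Dettweiler--Wewers, it was shown by Demeio and
Gvirtz-Chen \cite[Theorem 1]{DG} that $\PSL_2(p^2)$ is regular over $\QQ$
whenever some prime $\ell\leq41$, $\ell\neq31$, is a nonresidue modulo
$p$. Our contribution is the range $n\geq3$. The general results for
$\SL_n(q)$ require $n$ to exceed a multiple of $\varphi(q-1)$, see
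\cite{D1}, \cite{D2}, \cite{DR3}, and so cover finitely many $q$ for each
$n$. Nesterov \cite{Nes} treats certain even $n$ by means of cyclic
covers. We know of no earlier result giving $\PSL_3(p^2)$ or
$\PSL_4(p^2)$ for infinitely many $p$. For orthogonal groups over prime
fields, a theorem valid in all dimensions $\geq5$ is due to Zywina
\cite{Zyw}. One would like Theorem A for all $p$; we do not prove this
for any $n$.

We use families of quadratic twists, as do Hall \cite{Hall} and Zywina.
Their monodromy is bounded from below by combining Katz's middle
convolution \cite{Katz} with the classification of groups generated by
pseudo-reflections, a method taken from \cite{DR1} and \cite{Voe}. The
use of Atkin--Lehner involutions in the inverse Galois problem goes back
to Shih \cite{Shih}. The main new ingredient is the local system that we
twist. Its projectivization has values in $\PGL_2(p)$ and comes from a
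modular curve. A lift to $\GL_2(p^2)$ is specified by choosing an
eigenline at each elliptic point. If two of these points have complex
multiplication by different fields, and $p$ is inert in just one of them,
then duality and Frobenius act independently on the lifts. This forces
the monodromy of the convolution to contain $\SL_n(p^2)$. The determinant
is controlled by an involution of $\PP^1$ which carries the local system
to its dual.

Sections \ref{conv} and \ref{crit} establish a criterion for regularity.
Theorem A is proved in Sections \ref{modular} and \ref{three}, and
Theorem B in Section \ref{hyper}. No machine computation is used.

\vspace{2ex}
Throughout, $p$ is odd and $q=p^2$. Thus $8\mid q-1$, and every element
of $\FF_p$ is a square in $\FF_q$, so that $\PGL_2(p)\subset\PSL_2(q)$.
Local systems have coefficients in $\FF_q$, and groups act on the left.
We write $\V^\vee$ for the dual of $\V$, $\V^{(p)}$ for its twist by the
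Frobenius of $\FF_q$, and $\LL(h)$ for the rank one system attached to
$\sqrt h$. A matrix $A$ with $\rk(A-1)=1$ is a \emph{reflection} if
$\det A=-1$ and a \emph{transvection} if $\det A=1$.

%------------------------------------------------------------------

\section{Twists and convolution}\label{conv}

This section is topological. We compute the effect of a collision of two
singular points, and then give conditions under which a middle
convolution has large monodromy.

\subsection{}
Let $\V$ be a local system on a punctured sphere, with monodromy tuple
$(g_1,\dots,g_k)$ of product one. By \cite[\S1]{DW}, its parabolic
cohomology $W$ is the space of all
$(v_i)\in Z:=\bigoplus_i\im(g_i-1)$ satisfying
\begin{equation}\label{rel}
   v_1+g_1v_2+\dots+g_1\cdots g_{k-1}v_k=0,
\end{equation}
modulo the coboundaries $((g_i-1)v)_i$. If $\V$ is irreducible and
nontrivial, then
\begin{equation}\label{dim}
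   \dim W=\sum_i\rk(g_i-1)-2\rk\V .
\end{equation}
In a variation, a loop in the base acts on $W$ through the action of its
braid on cocycles, see \cite[Lemma 2.2 and Theorem 2.5]{DW}.

\begin{lem}\label{twist}
Suppose that $A=g_i$ and $B=g_{i+1}$ commute, and put
$Y=\im((A-1)(B-1))$.
\begin{enumerate}
\item[(i)] The full twist of these two points fixes the tuple. The
induced automorphism $\tau$ of $W$ has determinant $\det(AB|Y)$, and the
pair $(\im(\tau-1),\tau)$ is a subquotient of $(Y,AB)$.
\item[(ii)] If $A=B=-1$, the half twist acts unipotently on $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Only the entries $(v,w)=(v_i,v_{i+1})$ change. The half twist sends them
to $((1-B)v+Aw,\,v)$, which gives (ii). The full twist sends them to
\[
   (v+Ay,\;w-y),\qquad y=(B-1)v-(A-1)w\in Y .
\]
On the subspace $\{(Ay,-y)\mid y\in Y\}$ of $Z$ this map acts as $AB$,
and on the quotient it acts trivially. It fixes every coboundary and
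preserves the left side of \eqref{rel}. This proves (i).
\end{proof}

\subsection{}
Let $\V$ be an absolutely irreducible local system of rank at least two
on $\CC-\{P_1,\dots,P_k\}$, with local monodromy $A_i$ at $P_i$. As $u$
varies in the same space, the parabolic cohomology of $\V\otimes\LL(x-u)$
forms a local system $\MC(\V)$, the middle convolution with parameter
$-1$. It is absolutely irreducible, and $\MC(\MC(\V))\cong\V$. These facts
hold over any field of odd characteristic; see
\cite[Theorem 3.5, Corollary 3.6]{DR1}, and \cite{Voe}, \cite{DR2} for the
description by cocycles. The functor $\MC$ commutes with
$\V\mapsto\V^{(p)}$, and by Poincar\'e duality with $\V\mapsto\V^\vee$.

For a matrix $A$, let $\Lambda(A)$ be the multiset of eigenvalues of $-A$
on $\im(A-1)$.

\begin{defn}
A local system $\V$ is \emph{of linear type} if it is absolutely
irreducible and isomorphic to none of $\V^\vee$, $\V^{(p)}$,
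$\V^{(p)\vee}$. A matrix $A$ is \emph{$n$-admissible} if
\begin{itemize}
\item fewer than $n/2$ entries of $\Lambda(A)$ differ from $1$, and
\item either $\rk(A-1)\leq1$, or $A$ is semisimple and
$\Lambda(A)\cup\{1\}$ contains no coset of a nontrivial subgroup of
$\bar\FF_p^\times$.
\end{itemize}
\end{defn}

\begin{prop}\label{big}
Suppose that $\V$ is of linear type, that $\MC(\V)$ has rank $n\geq3$,
and that all $A_i$ are $n$-admissible. Suppose also that either some
$A_i$ is a reflection, or $n>8$ and the $A_i$ include a transvection and
the scalar $-1$. Then the monodromy group $G$ of $\MC(\V)$ contains
$\SL_n(q)$.
\end{prop}

\begin{proof}
Let $W$ be a stalk of $\MC(\V)$, with scalars extended to $\bar\FF_p$,
and let $B_i$ be the local monodromy at $P_i$. The $B_i$ generate $G$.
Lemma \ref{twist}, applied to $\V$ and to $\MC(\V)$, gives
$\rk(B_i-1)=\rk(A_i-1)$. Hence $B_i$ acts on $\im(B_i-1)$ as $-A_i$ acts
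on $\im(A_i-1)$. It follows that the Jordan blocks of $B_i$ have size at
most two, and that $B_i$ has the eigenvalue $1$ with multiplicity greater
than $n/2$. Moreover, reflections and transvections are interchanged, and
some $B_i$ is unipotent and nontrivial.

We show that $G$ is primitive. Otherwise $G$ permutes transitively the
summands of a nontrivial decomposition of $W$. Suppose $B_i$ has a cycle
of length $l>1$ on the summands. Then its minimal polynomial has a factor
$X^l-a$. The bound on Jordan blocks gives $p\nmid l$, so the eigenvalues
of $B_i$ contain a coset of $\mu_l$. Therefore $B_i$ is not unipotent,
and $\rk(B_i-1)=1$ by admissibility. The summands are then lines. A
nontrivial unipotent $B_j$ must preserve each of them, which is absurd.

Let $T$ be the normal closure in $G$ of a transvection $B_i$ (first
alternative) or of a reflection $B_i$ (second alternative). By Clifford's
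theorem $W|_T$ is isotypic. It is irreducible, because $\rk(B_i-1)=1$.
We now use the theorems of Zalesskii and Serezhkin. For $n\geq3$ and $p$
odd, a finite irreducible group generated by transvections is conjugate
to $\SL_n(q')$, $\SU_n(q')$ or $\mathrm{Sp}_n(q')$ for some power $q'$ of
$p$ \cite{ZS1}. For $n>8$, a finite irreducible group generated by
reflections is monomial, or its derived group is $\SL_n(q')$,
$\SU_n(q')$, $\Omega^{(\pm)}_n(q')$, or an alternating group on its fully
deleted permutation module \cite{ZS2}. The monomial case does not occur
here: the diagonal subgroup of $T$ would be a noncentral abelian normal
subgroup of the primitive group $G$.

All traces lie in $\FF_q$. So if $G\not\supset\SL_n(q)$, one of
$W^\vee,W^{(p)},W^{(p)\vee}$, call it $W'$, is isomorphic to $W$ as a
module for the irreducible normal subgroup $[T,T]$. By Schur's lemma
$W'\cong W\otimes\lambda$ for a character $\lambda$ of $G$. Comparing the
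eigenvalues of multiplicity greater than $n/2$ gives $\lambda(B_i)=1$ for
all $i$. Thus $W'\cong W$. Applying $\MC$ once more, we contradict the
assumption that $\V$ is of linear type.
\end{proof}

%------------------------------------------------------------------

\section{A criterion for regularity}\label{crit}

We now work over $\QQ$. To obtain the simple group, we need a rational
base on which the determinant takes its values in the $n$th powers.

\subsection{}
Let $\iota(x)=-x$. Let $\Sigma\subset\PP^1(\bar\QQ)-\{0\}$ be a finite
set, stable under $\iota$ and under the absolute Galois group $G_\QQ$.
Let $\F$ be an \'etale local system of rank $r\geq2$ on
$\PP^1_\QQ-\Sigma-\{0\}$. We denote its local monodromy at $P\in\Sigma$
by $A_P$, and assume that its local monodromy at $0$ is the scalar
$(-1)^\nu$, with $\nu\in\{0,1\}$. Let $\varepsilon_P$ be the product of
the entries of $\Lambda(A_P)$. Fix $d\geq1$ with $d\equiv\nu\bmod2$, and
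set
\[
   n=(d-2)r+\sum_{P\in\Sigma}\rk(A_P-1).
\]

\begin{thm}\label{criterion}
Assume $n\geq3$ and the following conditions.
\begin{enumerate}
\item[(a)] Geometrically, $\F$ is of linear type.
\item[(b)] All $A_P$ are $n$-admissible. Either one of them is a
reflection, or one of them is a transvection, $d\geq2$ and $n>8$.
\item[(c)] $\iota^*\F\cong\F^\vee\otimes\mu$ for a character $\mu$ of
$G_\QQ$ whose values are squares in $\FF_q^\times$.
\item[(d)] There is a pair $\pm y\in\Sigma$ of conjugate quadratic points
such that $\varepsilon_P=\pm1$ for all $P\neq\pm y$. If $8\mid n$, the
set $\Sigma_-=\{P\neq\pm y\mid\varepsilon_P=-1\}$ contains a rational
point and has fewer than $d$ elements.
\end{enumerate}
Then $\PSL_n(q)$ is regular over $\QQ$.
\end{thm}

\subsection{}
The proof takes up the rest of this section. We regard a polynomial $g$
of degree at most $d$ as a binary form of degree $d$; thus $g(\infty)$ is
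the coefficient of $x^d$. Let $S\subset\mathbb{A}^{d+1}_\QQ$ be the space
of such forms with distinct zeros, none of them in $\Sigma$. As $d+\nu$
is even,
\[
   \V=\F\otimes\LL(x^\nu g)
\]
is a local system on the complement of $\Sigma\times S$ and $\{g=0\}$ in
$\PP^1\times S$. Its local monodromy at a zero of $g$ is $-1$. By
\cite[Theorem 3.2]{DW} and \eqref{dim}, its parabolic cohomology is an
\'etale local system $\W$ of rank $n$ on $S$.

Over $\CC$, fix $d-1$ zeros of $g$ and let the last one move, using a
coordinate whose point at infinity is not singular. On this curve $\W$ is
the middle convolution of a quadratic twist of $\F$, with local
monodromies $A_P$ and $d-1$ times $-1$ at the finite singular points. By
(a), (b) and Proposition \ref{big}, the geometric monodromy group of $\W$
contains $\SL_n(q)$. Since this group is perfect, the same is true after
pullback along any tower of geometrically abelian covers.

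\subsection{}
We turn to $\det\W$. By Lemma \ref{twist}, its local monodromy is trivial
along the discriminant and equals $\varepsilon_P$ along the hyperplane
$g(P)=0$. Put $\Delta(g)=\prod_{P\in\Sigma_-}g(P)$, a polynomial function
defined over $\QQ$. Geometrically, $\det\W\otimes\LL(\Delta)$ is ramified
only along the two hyperplanes $g(\pm y)=0$. It is therefore the pullback
of a Kummer character of order dividing $q-1$ under the map
$g\mapsto(g(y),g(-y))$.

Choose $g_0\in S(\QQ)$ of the form $x^\nu\prod_i(x^2-a_i)$. Define
\[
   S'=\{(g,z)\in S\times\mathrm{Res}_{\QQ(y)/\QQ}\mathbb{G}_m
        \mid g(y)=g_0(y)\,z^{q-1}\}.
\]
This is a geometrically abelian cover of $S$. Since $d\geq1$, the linear
map $g\mapsto g(y)\in\QQ(y)$ is onto, so $S'$ is rational over $\QQ$. On
$S'$ we have
\[
   \det\W\cong\LL(\Delta)\otimes\psi
\]
for some character $\psi$ of $G_\QQ$.

Let $\V_0$ and $W_0$ be the fibres of $\V$ and $\W$ at the rational point
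$(g_0,1)$. The polynomial $x^\nu g_0$ is even, so
$\iota^*\V_0\cong\V_0^\vee\otimes\mu$. Poincar\'e duality gives
$W_0\cong W_0^\vee\otimes\mu\chi^{-1}$, where
$\chi:G_\QQ\to\FF_p^\times$ is the cyclotomic character. Hence
\[
   (\det W_0)^2=(\mu\chi^{-1})^n .
\]
Every value of $\mu\chi^{-1}$ is a square in $\FF_q$. Consequently every
value of $\det W_0$, and so of $\psi$, lies in $\pm(\FF_q^\times)^n$.

If $8\nmid n$, then $-1$ is an $n$th power in $\FF_q$, and we put
$S''=S'$. If $8\mid n$, choose $b\in\QQ^\times$ such that $\psi$ agrees
with $\LL(b)$ modulo $n$th powers. Let $S''\to S'$ be the double cover
$w^2=b\Delta(g)$. By (d), the values of $g$ at the points of
$\Sigma_-\cup\{\pm y\}$ are independent linear forms. The equation of
$S''$ can be solved for the value of $g$ at a rational point of
$\Sigma_-$, so $S''$ is again rational over $\QQ$.

In both cases $\det\W$ takes values in $(\FF_q^\times)^n$ on $S''$. The
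arithmetic and geometric monodromy groups of the projectivization of $\W$
on $S''$ are thus both equal to $\PSL_n(q)$. Identify an open part of
$S''$ with an open part of an affine space. By Bertini's theorem,
restriction to a general line defined over $\QQ$ preserves the geometric
monodromy. This proves Theorem \ref{criterion}. \qed

%------------------------------------------------------------------

\section{Local systems from modular curves}\label{modular}

We construct local systems of rank two to which Theorem \ref{criterion}
applies. They yield Theorem A, apart from one case with $n=3$.

\subsection{}
Let $N$ be squarefree and prime to $p$. Let $J\subset\PGL_2(\Af)$ be the
product of the groups $\PGL_2(\ZZ_l)$ for $l\nmid N$ and of the
normalizers of the standard Iwahori subgroups for $l\mid N$. The curve
\[
   Y_J=\PGL_2(\QQ)\backslash(\CC-\RR)\times\PGL_2(\Af)/J
\]
is the quotient of the upper half plane by $\Gamma_0^+(N)$, the extension
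of $\Gamma_0(N)$ by all Atkin--Lehner involutions. Let $J'$ be the kernel
of $J\to\PGL_2(p)$. By the theory of canonical models \cite{Milne}, the
cover $Y_{J'}\to Y_J$ and its deck transformations are defined over
$\QQ$. Away from the elliptic points it gives a representation $\rho$ of
the arithmetic fundamental group in $\PGL_2(p)$. Geometrically, $\rho$ is
the reduction of $\Gamma_0^+(N)$ modulo $p$, so its image contains
$\PSL_2(p)$. This remains true on any double cover, because $\PSL_2(p)$
has no subgroup of index two.

We use the curves in the table below. The lines are labelled by $N$,
except that line $2'$ is the pullback of line $2$ to a double cover. In
each line $s$ is a coordinate defined over $\QQ$, with its pole at the
cusp. We write $\eta_k=\eta(k\tau)$, and $s_2$ for the coordinate of line
$2$.
\[
\begin{array}{c|c|c|c|c|c|c}
\text{line}&h&s&(e_0,e_1,e_2)&\nu&m&(D_1,D_2)\\ \hline
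1 & & j &(6912,1728,0)&0&3&(1,3)\\
2 &(\eta_1/\eta_2)^{24}&(h+64)^2/h&(2304,256,0)&0&4&(2,1)\\
2'& &\sqrt{s_2}&(16,-16,0)&1&2&(2,1)\\
6 &(\eta_1\eta_2/\eta_3\eta_6)^4&h+81/h&(18,-18,-14)&1&2&(3,2)\\
7 &(\eta_1/\eta_7)^4&h+49/h&(14,-14,-13)&1&3&(7,3)\\
10&(\eta_1\eta_2/\eta_5\eta_{10})^2&h+25/h&(10,-10,-6)&1&4&(5,1)
\end{array}
\]
We use a line only if
\begin{equation}\label{inert}
   \Bigl(\frac{D_1D_2}{p}\Bigr)=-1;
\end{equation}
this implies $p\nmid Nm$. Then $\rho$ is unramified outside
$s=\infty,e_0,e_1,e_2$, and its inertia groups there have orders
$p,\,2^\nu,\,2,\,m$. For $i=1,2$, the point $e_i$ has complex
multiplication by $\QQ(\sqrt{-D_i})$. If $\nu=0$, then $e_0$ is only an
auxiliary point.

These data are classical and can be checked as follows. The function $h$
is a Hauptmodul for $\Gamma_0(N)$ if $N=2,7$, and for
$\langle\Gamma_0(N),w_2\rangle$ if $N=6,10$. The remaining involution is
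$h\mapsto h_0^2/h$, where $h_0=64,9,7,5$ for $N=2,6,7,10$. Its fixed
points $h_0$ and $-h_0$ are the images of $\sqrt{-N}/N$ and of
$\frac{1+\sqrt{-1}}2$, $\frac{3+\sqrt{-3}}6$, $\frac{7+\sqrt{-7}}{14}$,
$\frac{5+\sqrt{-5}}{10}$, respectively. The other elliptic points are the
simple zeros in the modular equations
\begin{align*}
 s_2(3\tau)-256&=(h-1)^2(h^2+14h+81)/h &&(N=6),\\
 j(7\tau)&=(h^2+5h+1)^3(h^2+13h+49)/h &&(N=7),\\
 s_2(5\tau)&=(h+1)^4(h^2+6h+25)/h &&(N=10).
\end{align*}

\begin{lem}\label{CM}
Let $i\in\{1,2\}$. The inertia group of $\rho$ at $e_i$ has two
eigenlines in $\FF_q^2$. They are defined over $\FF_p$ if and only if
$-D_i$ is a square modulo $p$. An element of the decomposition group
fixes both lines if it fixes $\sqrt{-D_i}$, and exchanges them otherwise.
\end{lem}

\begin{proof}
Line $2'$ follows from line $2$. In the other lines, let $z$ be a point
of the upper half plane above $e_i$. Its stabilizer is generated by an
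integer matrix $\gamma$ whose determinant divides $N$. The discriminant
of the characteristic polynomial of $\gamma$ is prime to $p$ and equals
$-D_i$ times a square. This proves the first two assertions.

Let $\sigma\in G_\QQ$. We use the main theorem of complex multiplication,
and the fact that complex conjugation sends the point $[z,1]$ of $Y_{J'}$
to $[\bar z,1]$. Together they give $\sigma[z,1]=[z,a]$, where
$a\gamma a^{-1}=\gamma$ if $\sigma$ fixes $\sqrt{-D_i}$, and
$a\gamma a^{-1}=\tr(\gamma)-\gamma$ otherwise. Since $e_i$ is rational,
we also have $\sigma[z,1]=[z,b]$ with $b\in J$. Up to inversion, the
reductions of such $b$ are the images under $\rho$ of the elements of the
decomposition group above $\sigma$. Now $b\in\QQ(\gamma)^\times aJ'$.
Hence, modulo $p$, the element $b$ conjugates $\gamma$ to $\gamma$ in the
first case and to $\tr(\gamma)-\gamma$ in the second.
\end{proof}

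\subsection{}
Fix a line of the table satisfying \eqref{inert}, and a field $K$ in
which $\QQ$ is algebraically closed. Let $s=f(x)$ be an even function of
degree two in $K(x)$ such that
\begin{equation}\label{fcond}
   f(0)=e_0,\qquad f^{-1}(e_i)=\{\pm x_i\}\ \text{ with }\
   x_i\in\sqrt{-D_i}\,K^\times\quad(i=1,2).
\end{equation}
We assume that the poles of $f$ are $K$-rational. Let $U$ be the
complement in $\PP^1_K$ of the poles and of $0,\pm x_1,\pm x_2$.

\begin{prop}\label{lift}
The projective representation $f^*\rho$ lifts to a local system $\F$ of
rank two on $U$ with the following properties.
\begin{enumerate}
\item[(i)] The local monodromy is $(-1)^\nu$ at $0$, a transvection at
each pole, a reflection at $\pm x_1$, and conjugate to
$\diag(1,\zeta^{\pm1})$ at $\pm x_2$, where $\zeta$ has order $m$.
\item[(ii)] Geometrically, $\F$ is of linear type.
\item[(iii)] $\iota^*\F\cong\F^\vee\otimes\mu$ for a character $\mu$ of
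$G_K$ whose values are squares in $\FF_q^\times$.
\end{enumerate}
\end{prop}

\begin{proof}
The geometric fundamental group of the punctured $s$-line is free. So we
may lift $\rho$ geometrically to $\SL_2(q)$, with unipotent monodromy at
$\infty$. At $e_i$ this lift has eigenvalues
$\alpha_i^{\pm1}\in\FF_q$, where $\alpha_1^2=-1$ and $\alpha_2^2$ has
order $m$. We label the two eigenlines $+$ and $-$ accordingly. Pull the
lift back by $f$, and twist by the character with local monodromy
$\alpha_i^{\mp1}$ at $\pm x_i$. We get a geometric lift $\tilde\rho$ of
$f^*\rho$ satisfying (i). It is the only lift which is $(-1)^\nu$ at $0$,
unipotent at the poles, and trivial on the line labelled $\pm$ at
$\pm x_i$. Indeed, two such lifts differ by an everywhere unramified
character.

The geometric fundamental group preserves the labels. By Lemma \ref{CM}
and \eqref{fcond}, an element of $\pi_1(U)$ exchanges the labels above
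$e_i$ exactly when it exchanges $x_i$ and $-x_i$. So the conditions
characterizing $\tilde\rho$ are Galois invariant. By uniqueness,
\begin{equation}\label{descent}
   \tilde\rho(\gamma\alpha\gamma^{-1})=M\tilde\rho(\alpha)M^{-1}
\end{equation}
for all $\alpha\in\pi_1(U_{\bar K})$, all $\gamma\in\pi_1(U)$, and every
lift $M$ of $f^*\rho(\gamma)$. A rational tangential base point at a pole
gives a section $G_K\to\pi_1(U)$ normalizing the inertia group there.
Under $f^*\rho$, this section preserves the fixed line of the
transvection. It thus has a unique lift to $\GL_2(q)$ acting trivially on
that line. By \eqref{descent}, this extends $\tilde\rho$ to $\pi_1(U)$,
and we obtain $\F$.

The four systems $\F$, $\F^\vee=\F\otimes(\det\F)^{-1}$, $\F^{(p)}$ and
$\F^{(p)\vee}$ are lifts of the same projective representation. Its
geometric image has trivial centralizer in $\PGL_2(\bar\FF_p)$, so
distinct geometric lifts are not isomorphic. Duality changes the
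eigenline with eigenvalue $1$ both at $x_1$ and at $x_2$. By Lemma
\ref{CM} and \eqref{inert}, Frobenius changes it at exactly one of these
points. This proves (ii).

Since $f\circ\iota=f$, we have $\iota^*\F\cong\F\otimes\theta$ for a
character $\theta$ of $\pi_1(U)$. By construction $\theta$ equals
$(\det\F)^{-1}$ geometrically. So $\mu=\theta\det\F$ is a character of
$G_K$, and $\iota^*\F\cong\F^\vee\otimes\mu$. Applying $\iota$ twice
gives $\theta\cdot\iota^*\theta=1$. Both $\theta$ and $\det\F$ extend
across the rational fixed point $0$ of $\iota$, and there $\theta^2=1$.
Finally, every lift to $\GL_2(q)$ of an element of $\PGL_2(p)$ has square
determinant. Evaluating $\mu$ at $0$ now gives (iii).
\end{proof}

\subsection{}\label{covers}
We need functions $f$ as above, with $c=1$ or $c=2$ distinct poles. In
every line except line $6$, the number $e_0-e_i$ is $D_i$ times a square,
for $i=1,2$. So $f=e_0+x^2$ satisfies \eqref{fcond} over $\QQ$, with
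$c=1$. For $c=2$ we take
\begin{equation}\label{ft}
   f=\frac{tx^2-e_0}{x^2-1},\qquad\text{so that}\quad
   x_i^2=\frac{e_i-e_0}{e_i-t}.
\end{equation}
Outside line $6$, choose $t\in\QQ-\{e_0\}$ such that $e_1-t$ and $e_2-t$
are nonzero squares; there are infinitely many such $t$. In line $6$,
choose $t\neq e_0$ with
\begin{equation}\label{conic}
   e_1-t=3\xi_1^2,\qquad e_2-t=\xi_2^2,\qquad \xi_1\xi_2\neq0,
\end{equation}
for instance $t=-30$. Then $x_1=2\sqrt{-3}/\xi_1$ and
$x_2=4\sqrt{-2}/\xi_2$.

We apply Theorem \ref{criterion} to $\F\otimes\LL(x^2-x_2^2)^k$, with
$y=x_2$. Here $k\in\{0,1\}$, and $k=1$ is allowed only if $m>2$. Then
\[
   n=c+2k+2d .
\]
Conditions (a) and (c) follow from Proposition \ref{lift}. The multiset
$\Lambda(A_P)$ is $\{1\}$ at the reflections $\pm x_1$ and $\{-1\}$ at
the poles. At $\pm x_2$ it is $\{-\zeta^{\pm1}\}$ if $k=0$ and
$\{1,\zeta^{\pm1}\}$ if $k=1$. So (b) holds, and $\Sigma_-$ is the set of
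poles. We use the following choices.
\[
\begin{array}{c|c|c|c}
\text{line}&(c,k)&d&n\\ \hline
7,\ 10&(1,0),(2,0),(1,1),(2,1)&1,3,5,\dots&\text{all }n\geq3\\
1,\ 2&(1,0),(2,0),(1,1)&2,4,6,\dots&n\geq5,\ 4\nmid n\\
2'&(1,0),(2,0)&1,3,5,\dots&n\equiv0,3\bmod4\\
6&(2,0)&1,3,5,\dots&n\equiv0\bmod4
\end{array}
\]
Whenever $8\mid n$ we have $c=2$ and $d\geq3$, so (d) holds as well.

This proves Theorem A for all $n\geq3$ if one of $2,5,21$ is a nonresidue
modulo $p$. The primes $3,5,7$ are among these. For the other primes in
Theorem A, the numbers $2,5,21$ are residues, and hence $3,7,6$ are
nonresidues. For them, lines $1$ and $6$ give all $n\geq4$.

%------------------------------------------------------------------

\section{The remaining case in rank three}\label{three}

The proof of Theorem A is completed by the next result. Here it is the
double cover \eqref{ft} that moves, and we compute the monodromy
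directly.

\begin{prop}\label{threeprop}
If $\bigl(\frac6p\bigr)=-1$ and $\bigl(\frac5p\bigr)=1$, then $\PSL_3(q)$
is regular over $\QQ$.
\end{prop}

\subsection{}
Note that $p>5$. We use line $6$. Equations \eqref{conic} define the
rational conic $C:\xi_2^2-3\xi_1^2=4$. Apply Proposition \ref{lift} over
$K=\QQ(C)$, and put
\[
   \V=\F\otimes\LL(x(x+1)).
\]
This system has reflections at $\pm x_1,\pm x_2$, a transvection at $1$,
the negative of a transvection at $-1$, and no other singularity. Its
parabolic cohomology $\W$ is a local system of rank three on an open part
of $C$. The projective monodromy of $\W$ along a loop depends only on the
mapping class of the six-pointed sphere which the loop induces
\cite[Lemma 2.2, Remark 2.3]{DW}. The six points collide only for
$t=e_0,e_1,e_2,\infty$.

A small loop in $C$ around a point with $t=e_1$, $e_2$ or $\infty$
induces the full twist of the pair $\pm x_1$, $\pm x_2$ or $\pm1$,
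respectively. The disk containing this pair is mapped by $f$ into a small
neighbourhood of $e_1$, $e_2$ or $\infty$. So the two local monodromies
commute. Their eigenvalues are $\pm1$, and by Lemma \ref{twist} the loop
acts, up to a scalar, with determinant $\pm1$.

The map $t:C\to\PP^1$ is unramified over $e_0$. Take a simple arc from
$t$ to $e_0$ avoiding $e_1,e_2,\infty$. Its inverse image under $f$ is a
simple closed curve $\gamma$ with three singular points on each side.
Moving $t$ along the arc, once around $e_0$ and back, gives a loop in $C$
which induces the square of the Dehn twist along $\gamma$. The monodromy
of $\V$ along $\gamma$ has determinant $1$ and projective order two, so
its square is $-1$. The mapping class conjugates the fundamental group of
the side containing $x=1$ by $\gamma^{\pm2}$, and fixes that of the other
side. Up to a scalar, it therefore induces a map $\sigma_\gamma$ on the
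stalk $W$ such that
\begin{itemize}
\item $\sigma_\gamma=1$ on the classes which are trivial on the side
containing $1$;
\item $\sigma_\gamma=-1$ on the classes which are trivial on the other
side.
\end{itemize}
As $\V$ has no cohomology on $\gamma$, the space $W$ is the direct sum of
these two subspaces. By \eqref{dim} they have dimensions $2$ and $1$. So
$\sigma_\gamma$ is a reflection.

Since $C$ has genus zero, it follows that $\det\W$ is geometrically
trivial modulo cubes. Its class modulo cubes is thus a character $\delta$
of $G_\QQ$. Replacing a rational point $(\xi_1,\xi_2)$ by
$(-\xi_1,-\xi_2)$ preserves $f$ and exchanges $x_i$ with $-x_i$. This
replaces the fibre of $\V$ by its dual, up to a character of $G_\QQ$. As
$\W$ has rank three, Poincar\'e duality gives $\delta=\delta^{-1}$, whence
$\delta=1$. So the arithmetic projective monodromy group of $\W$ lies in
$\PSL_3(q)$.

\subsection{}
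We compute three of the reflections $\sigma_\gamma$. In the coordinate
$6\tau$, the group $\Gamma_0^+(6)$ is the rotation subgroup of the
reflection group of the quadrilateral with vertices
$\infty$, $\sqrt{-6}$, $2+\sqrt{-2}$, $3+\sqrt{-3}$. This provides
standard generators. After one braid move we get simple loops based at
$t$ around $e_1,\infty,e_2,e_0$, in this cyclic order, the first three of
which have projective monodromy
\[
 r_1=\frac1a\begin{pmatrix}3&-12\\1&-3\end{pmatrix},\qquad
 u=\begin{pmatrix}1&6\\0&1\end{pmatrix},\qquad
 r_2=\frac1b\begin{pmatrix}2&-6\\1&-2\end{pmatrix}.
\]
Here $a^2=-3$ and $b^2=-2$, and one has $(r_1ur_2)^2=-1$. Lift these three
loops to the $x$-line. For suitable signs of $a$ and $b$, the monodromy
tuple of $\V$ is then
\[
   (g_1,\dots,g_6)=(r_1,\,u,\,r_2,\,-r_1,\,-u,\,-r_2).
\]
There are three arcs from $t$ to $e_0$ which leave $t$ between two of the
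three loops and do not meet them again. The corresponding curves $\gamma$
enclose the points numbered $\{1,2,3\}$, $\{2,3,4\}$ and $\{6,1,2\}$. Let
$\sigma_1,\sigma_2,\sigma_3$ be the associated reflections.

A parabolic cocycle is the same as a tuple of affine maps $\tilde g_i$ of
the $(X,Y)$-plane, with linear parts $g_i$ and product one, each having a
fixed point. Adding a coboundary means moving the origin. We put the
origin at the unique fixed point of $\tilde g_5$. A class in $W$ is then
determined by the fixed lines of the other five maps. These have the form
$Y=c_2$ for $\tilde g_2$, and $X-z_iY=c_i$ for $i=1,3,4,6$, where
\[
   z_1=3+a,\qquad z_3=2+b,\qquad z_4=3-a,\qquad z_6=2-b .
\]
A class is trivial on one of our three triples exactly when the three
lines are concurrent. Put $e=a+b$ and $\kappa=ab$, so that $\kappa^2=6$
and $(a-b)e=-1$. Then $\sigma_i$ fixes the kernel of $\phi_i$, where
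\begin{align*}
   \phi_1&=c_1-c_3+(1+a-b)c_2,\\
   \phi_2&=c_3-c_4+(e-1)c_2,\\
   \phi_3&=c_6-c_1-(e+1)c_2 .
\end{align*}
In the coordinates $(c_1,c_2,c_3,c_4,c_6)$, it negates the class $w_i$
given by
\begin{align*}
   w_1&=(-a,\ (5+a-b)/6,\ -b,\ 0,\ 0),\\
   w_2&=(0,\ (1+e)/6,\ 1+a,\ a,\ 0),\\
   w_3&=(b-1,\ (1-e)/6,\ 0,\ 0,\ b).
\end{align*}
To see that the $w_i$ are cocycles, one checks that the product of the
three affine maps of the triple fixes the origin. Indeed, applied from
right to left, these maps take the origin back to itself by way of
$(2-b,1),(3-a,1)$ for $w_1$, of $(3+a,1),(1+e,0)$ for $w_2$, and of
$(e-1,0),(2+b,1)$ for $w_3$.

Substitution gives
\[
   M=\bigl(3\phi_i(w_j)\bigr)_{i,j}=
   \begin{pmatrix}
     -\kappa&-(3+2a)&-2(1-b)\\
     -(3-2a)&\kappa&(1-b)e\\
     -2(1+b)&-(1+b)e&\kappa
   \end{pmatrix},
   \qquad \det M=-108 .
\]
From $\sigma_i(w)=w-2\phi_i(w)w_i/\phi_i(w_i)$ we obtain
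\begin{gather}
   \tr(\sigma_1\sigma_3)=-9,\qquad
   \tr(\sigma_2\sigma_3)=9-4\kappa\notin\FF_p,\label{tr2}\\
   \tr(\sigma_1\sigma_2\sigma_3)-\tr(\sigma_3\sigma_2\sigma_1)
      =48e/\kappa\neq0.\label{tr3}
\end{gather}

\subsection{}
We claim that the involutions $-\sigma_i$ generate $\SL_3(q)$. Let $H$ be
the group they generate. Since $\det M\neq0$, a nonzero invariant
subspace contains some $w_i$. Since $M_{13}M_{31}M_{23}M_{32}\neq0$, it
contains all of them. So $H$ is irreducible.

For $q=p^2$ with $p\equiv\pm1\bmod5$, an irreducible maximal subgroup of
$\SL_3(q)$ has odd order, or is monomial, or contains a conjugate of
$\SL_3(p)$, $\SU_3(p)$ or $\mathrm{SO}_3(q)$ as a normal subgroup of
index dividing $3$; see \cite[Tables 8.3, 8.4]{BHR}. If $H$ is proper,
it is therefore monomial or lies in a conjugate of one of these three
groups.

The orthogonal group is excluded by \eqref{tr3}. In $\SL_3(p)$ and in
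$\SU_3(p)$, an element which is conjugate to its inverse has its trace in
$\FF_p$; so \eqref{tr2} excludes these two groups. A product of two
monomial reflections has trace $0$, $\pm1$ or $3$, unless both exchange
the same two coordinate lines. As $p>5$, \eqref{tr2} would force all
three $\sigma_i$ to exchange the same two lines, and $H$ would be
reducible. This proves the claim.

Hence the geometric and arithmetic projective monodromy groups of $\W$
both equal $\PSL_3(q)$. Since $C\cong\PP^1_\QQ$, Proposition
\ref{threeprop} follows, and with it Theorem A. \qed

%------------------------------------------------------------------

\section{Hypergeometric local systems}\label{hyper}

We prove Theorem B by applying Theorem \ref{criterion} in higher rank,
and end with a remark on the range of primes in \cite{DW}.

\subsection{}
Let $\ell$ be as in Theorem B. The number $r=(\ell-1)/2$ is even, and $p$
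is a nonresidue modulo $\ell$. Take $\omega\in\bar\FF_p^\times$ of order
$\ell$ and put
\[
   \Phi_\pm=\prod_{(a/\ell)=\pm1}(X-\omega^a)\in\FF_q[X].
\]
These polynomials are coprime and self-reciprocal, have constant term
$1$, and are exchanged by Frobenius. We use Levelt's theorem
\cite[Proposition 3.3, Theorem 3.5]{BH}, whose proof is valid over any
field. It gives an absolutely irreducible local system $\HH$ of rank $r$
on $\CC-\{\pm\sqrt\ell\}$, whose local monodromy has characteristic
polynomial $\Phi_\pm$ at $\pm\sqrt\ell$ and is a transvection $A_\infty$
at $\infty$. These conditions determine $\HH$ up to isomorphism.

An element of $G_\QQ$ exchanges $\pm\sqrt\ell$ exactly when it acts on
$\mu_\ell$ by a nonresidue. By the branch cycle argument and uniqueness,
$\HH$ is isomorphic to all its Galois conjugates. So its projectivization
descends to $\QQ$. As in Proposition \ref{lift}, we extend $\HH$ itself
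to $\QQ$, by letting a tangential section at $\infty$ act trivially on
the line $\im(A_\infty-1)$.

Uniqueness also gives $\HH\cong\HH^\vee\otimes\mu$ for a character $\mu$
of $G_\QQ$. This duality pairs $\im(A_\infty-1)$ with the line
$\HH/\ker(A_\infty-1)$. The section conjugates $A_\infty$ to powers of
itself, so it acts on the second line through $\FF_p^\times$. Hence $\mu$
has values in $\FF_p^\times$.

\subsection{}
Let $1\leq c\leq2r$. Choose an even function $f\in\QQ(x)$ of degree $2r$
with exactly $c$ distinct poles, all rational and different from $0$. A
sum of powers of functions $(x^2-k^2)^{-1}$, together with a power of
$x^2$ if $c$ is odd, will do. After adding a constant we may assume that
$f$ is unramified over $\pm\sqrt\ell$. Then the geometric monodromy group
of $f^*\HH$ contains all conjugates of the local monodromies at
$\pm\sqrt\ell$, and so equals that of $\HH$.

Let $\theta$ be a character of order four on
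$\PP^1_\QQ-\{\pm\sqrt{-1}\}$ which is totally ramified at both points and
trivial at the rational point $0$. Then $\iota^*\theta=\theta^{-1}$. We
apply Theorem \ref{criterion} to $\F=f^*\HH\otimes\theta$, with $\nu=0$,
$y=\sqrt{-1}$ and an even $d\geq2r+2$. Here
\[
   n=r(4r+d)+c .
\]

The local monodromy at $y$ distinguishes $\F$ from $\F^\vee$, and that at
a point above $\sqrt\ell$ distinguishes it from $\F^{(p)}$ and
$\F^{(p)\vee}$. This gives (a), and (c) holds with the character $\mu$
above. The poles carry transvections. At the other points of $\Sigma$
the matrix $A_P$ is semisimple, and the set $\Lambda(A_P)\cup\{1\}$
consists of $1$ together with either one primitive fourth root of unity
or the negatives of the roots of one of $\Phi_\pm$. Such a set contains
no coset of a nontrivial subgroup. As $n>\max(2r,8)$, condition (b)
holds. Finally, $\varepsilon_P=1$ above $\pm\sqrt\ell$, so $\Sigma_-$ is
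the set of poles, and (d) holds because $c<d$.

As $c$ and $d$ vary, $n$ takes every value greater than
$6r^2+2r=(\ell-1)(3\ell-1)/2$. This proves the first assertion of Theorem
B. The second follows, since the conditions
$\bigl(\frac\ell p\bigr)=1$ for distinct $\ell$ are independent and each
has density $1/2$. \qed

\begin{rem}\label{gap}
Theorem 5.3 of \cite{DW} allows all $p>7$ which are not totally split in
$\QQ(\sqrt{-3},\sqrt{-7})$. However, the variation used there has finite
monodromy, so its parabolic cohomology carries an invariant nondegenerate
Hermitian form \cite{DW2}. For an element $B$ of a unitary group in two
variables, the projective invariant
$\tr(B)^2/\det B=\tr(B)\,\overline{\tr(B)}$ is real. In that example it
therefore lies in $\QQ(\sqrt{21})$. If $p\equiv5,17,20\bmod21$, it reduces
to an element of $\FF_p$, and the geometric projective monodromy group
cannot be $\PSL_2(p^2)$. So the example applies only when
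$\bigl(\frac{21}p\bigr)=-1$, and Theorem A covers all these primes. The
same consideration affects the case $n=2$, $p\equiv-1\bmod5$ of
\cite{Nes}.
\end{rem}

\end{document}
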